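\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rmks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Classification of closed ancient solutions of the inverse mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed embedded ancient solution of the inverse mean curvature flow in $\R^{n+1}$ is uniquely determined by the backward limit of its normalized area measure. No convexity, symmetry or curvature bound is assumed. In the class of weak solutions of Huisken and Ilmanen we obtain a complete classification: ancient solutions with compact level sets are in an order preserving bijection with the compactly supported measures whose upper $n$-dimensional density is infinite on the whole support. In particular, a compact set is the backward limit of such a solution exactly when its $n$-dimensional Hausdorff measure is zero. We also classify the smooth starshaped ancient solutions, and we construct smooth ones coming out of any closed submanifold of codimension at least two.
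\end{abstract}

\section{Introduction}
This article is concerned with the inverse mean curvature flow in Euclidean space. A family of embeddings $\varphi:M\times(T_0,T_1)\to\R^{n+1}$ of a closed $n$-manifold is a solution if
\begin{equation}\label{IMCF}
\frac{\partial\varphi}{\partial t}=\frac{\nu}{H},
\end{equation}
where $\nu$ is the outer unit normal and $H>0$ is the mean curvature. The behaviour forwards in time is well understood. Starshaped hypersurfaces evolve smoothly forever and become round \cite{Ge,Ur}. Other hypersurfaces may develop singularities, but they have a unique evolution in the weak sense introduced by Huisken and Ilmanen \cite{HI01} to prove the Riemannian Penrose inequality. Our aim is to describe the ancient solutions, those with $T_0=-\infty$.

The earlier results on this problem characterize the expanding sphere. It is the only closed homothetic solution \cite{DLW}, and the only weak solution with compact level sets in $\R^{n+1}\setminus\{0\}$ \cite[\S 7]{HI01}. Risa and Sinestrari \cite{RS} proved by Alexandrov reflection, for \eqref{IMCF} and for a very general class of expansive flows, that a closed embedded solution which comes out of a point is a sphere. They noted that no other closed ancient solution was known, and that a convex one would have to come out of a larger set, such as a segment. Weak solutions issuing from a point of a Riemannian manifold are studied in \cite{MRS,BMRSX,ABM}. This leaves two questions: which sets can an ancient solution come out of, and how many solutions come out of a given set?

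We answer both questions for weak solutions. Since the area of the evolving hypersurface $M_t$ is proportional to $e^t$, it is natural to consider the measures $e^{-t}\Hs^n\llcorner M_t$. We show that they converge, as $t\to-\infty$, to a measure $\mu$ whose support is the initial set, and that \emph{$\mu$ determines the solution}. The measures which occur are exactly those with infinite upper $n$-density at each point of their support. The initial sets are then the compact sets with $\Hs^n$-measure zero. From this point of view, the rigidity of the sphere expresses the fact that a point carries only one measure, up to a factor.

Every smooth closed embedded ancient solution agrees with one of these weak solutions for very negative times, so it is also determined by its measure. We do not characterize in general the measures which give smooth solutions. We do so in the starshaped class, where we obtain a complete list of the smooth ancient solutions. For $n\geq2$ it contains infinite dimensional families coming out of a segment, a tripod, or a cone over a thin Cantor set. We also prove smoothness for very negative times when $\mu$ is a smooth positive density on a closed submanifold of codimension at least two. This gives, for instance, ancient tori of every knot type in $\R^3$, which are ancient versions of the thin torus discussed in \cite[\S1]{HI01}.

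The result may be compared with the theory for the mean curvature flow. There, the classification theorems for closed ancient solutions in \cite{DHS,ADS,BL,CDZ} assume convexity, noncollapsing or cylindrical asymptotics, and they produce finite dimensional families. Here the family is infinite dimensional, and no hypothesis of this kind is needed. On the other hand, unlike the argument of \cite{RS}, our proof uses the divergence structure of \eqref{IMCF} and does not apply to general speeds.

As reflection cannot detect solutions without symmetries, we use instead the equation $-\dv(w\,Dw/|Dw|)=\mu$, satisfied by $w=e^{-u}$, where $u$ is the arrival time of the flow. In view of Moser's approximation \cite{Mo}, this is a limit as $p\to1$ of the $p$-Laplace equation with datum $\mu$. We first prove that $w$ is comparable to a maximal function of $\mu$, in analogy with the potential estimates of Kilpel\"ainen and Mal\'y \cite{KM}. We then compare two solutions with the same $\mu$ by testing with functions of their quotient, in the spirit of D\'iaz and Sa\'a \cite{DS}. This leaves an error term concentrated on the initial set, where both solutions are infinite, and the main difficulty is to determine its sign. We do this by blowing up at a typical point of $\mu$ and proving that the two limits differ by a translation in time.

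\section{Solutions coming out of a measure}

By a smooth ancient solution we mean a solution of \eqref{IMCF}, defined for $t\in(-\infty,T_1)$, such that $M_t=\varphi(M,t)$ is the boundary of a bounded open set $\Omega_t$. We allow $M$ to be disconnected. The hypersurfaces $M_t$ foliate the region they sweep, and the arrival time $u$, defined by $u=t$ on $M_t$, satisfies $\dv(Du/|Du|)=|Du|=H$.

We write $B_r(x)$ for open balls, $|E|$ for the volume of a set, $|D\one_E|$ for its perimeter measure and $P(E)$ for its perimeter. The mass of a measure $\mu$ is $\|\mu\|$. A \emph{cutoff} is a nonnegative Lipschitz function with compact support. Our reference for $BV$ functions is \cite{AFP}.

\begin{defin}\label{weak}
A locally Lipschitz function $u$ on an open set $U\subset\R^{n+1}$ is a weak solution of \eqref{IMCF} if there is a measurable vector field $z$ such that
\begin{equation}\label{calib}
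|z|\leq1,\quad \la z,Du\ra=|Du| \ \text{ a.e.},\qquad \dv z=|Du|\ \text{ in }\mathcal D'(U).
\end{equation}
A weak ancient solution is a continuous function $u:\R^{n+1}\to[-\infty,+\infty)$ which tends to $+\infty$ at infinity and is a weak solution outside the compact set $K=\{u=-\infty\}$. We call $K$ the initial set, and we write $\Omega_t=\{u<t\}$.
\end{defin}

\begin{defin}
A smooth or weak ancient solution comes out of the measure $\mu$ if $e^{-t}|D\one_{\Omega_t}|$ converges weakly to $\mu$ as $t\to-\infty$. A nonzero finite Borel measure $\mu\geq0$ with compact support is admissible if the function
\[
\Mx\mu(x)=\sup_{r>0}\frac{\mu(B_r(x))}{r^n}
\]
equals $+\infty$ at every point of $\supp\mu$.
\end{defin}

\begin{rmks*}~
\begin{enumerate}
\item In \cite{HI01}, $u$ is called a weak solution if it minimizes $v\mapsto\int(|Dv|+v|Du|)$ under compactly supported perturbations. The formulation \eqref{calib}, for which see \cite[\S3]{HI01} and \cite{Xu}, is equivalent. It implies minimality by an integration by parts. Conversely, minimality gives $-\int\phi|Du|\leq p(D\phi)$ for $\phi\in C_c^\infty(U)$, where
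\[
p(V)=\int_{\{Du\neq0\}}\frac{\la V,Du\ra}{|Du|}+\int_{\{Du=0\}}|V|.
\]
By the Hahn--Banach theorem, $D\phi\mapsto-\int\phi|Du|$ extends to a linear functional on $L^1(U;\R^{n+1})$ dominated by $p$. The field which represents it satisfies \eqref{calib}.
\item Dirac masses are admissible, and they correspond to spheres. More generally, a nonzero finite measure with compact support is admissible if, for some $c>0$ and $d<n$, we have $\mu(B_r(x))\geq cr^d$ for $x\in\supp\mu$ and $r\leq1$.
\item If $u$ comes out of $\mu$, then $u-s$ comes out of $e^s\mu$, and $u(\cdot/\lambda)$ comes out of the measure $A\mapsto\lambda^n\mu(A/\lambda)$.
\end{enumerate}
\end{rmks*}

Our main result is the following classification.

\begin{thm}\label{main}
Let $n\geq1$.
\begin{enumerate}
\item[(i)] Every weak ancient solution $u$ comes out of an admissible measure $\mu$. The initial set is $\supp\mu$ and, for a constant $C=C(n)$,
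\begin{equation}\label{twosided}
C^{-1}\Mx\mu\leq e^{-u}\leq C\,\Mx\mu\quad\text{on }\R^{n+1}.
\end{equation}
\item[(ii)] For every admissible $\mu$, there is exactly one weak ancient solution $u_\mu$ which comes out of $\mu$.
\item[(iii)] Let $\mu_1,\mu_2$ be admissible. If $\mu_1\leq\mu_2$, then $\{u_{\mu_1}<t\}\subset\{u_{\mu_2}<t\}$ for all $t$. If this inclusion holds for all sufficiently negative $t$, then $\mu_1\leq\mu_2$.
\item[(iv)] Every smooth ancient solution comes out of an admissible measure $\mu$, and $\Omega_t=\{u_\mu<t\}$ for all sufficiently negative $t$. Two smooth ancient solutions which come out of the same measure coincide as long as both exist.
\end{enumerate}
\end{thm}

\begin{cor}\label{sets}
A nonempty compact set $K$ is the initial set of a weak ancient solution if and only if $\Hs^n(K)=0$. A smooth or weak ancient solution is invariant under all isometries which preserve its measure; in particular, it is rotationally symmetric about the affine hull of its initial set.
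\end{cor}

When $K$ is a point, the last statement is the theorem of \cite{RS} for the flow \eqref{IMCF}. The proofs use the following facts on the initial value problem, see \cite[\S1, Lemma 1.6, Theorems 2.2 and 3.1]{HI01}. In part (b), recall that $\min\{v,T\}$ is a weak solution whenever $v$ is.

\begin{thm}[Huisken--Ilmanen]\label{HI}~
\begin{enumerate}
\item[(a)] Let $W\subset\R^{n+1}$ be a nonempty bounded open set with smooth boundary, and let $\tau\in\R$. There is a locally Lipschitz function $v\geq\tau$, equal to $\tau$ on $\overline W$ and tending to $+\infty$ at infinity, which is a weak solution outside $\overline W$. It satisfies $|Dv|\leq C(n)/\dist(\cdot,W)$ a.e., and $P(\{v<t\})\leq e^{t-\tau}P(W)$ for $t>\tau$.
\item[(b)] Let $u,v$ be weak solutions in $U$ and let $T\in\R$. If the set $\{u<\min\{v,T\}\}$ is relatively compact in $U$, then it is empty.
\end{enumerate}
\end{thm}

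We begin by showing that the smooth solutions are included among the weak ones.

\begin{lem}\label{extension}
For every smooth ancient solution there is a weak ancient solution $u$ such that $\{u<t\}=\Omega_t$ for all sufficiently negative $t$.
\end{lem}

\begin{proof}
Fix $T<T_1$ and let $u_0$ be the arrival time on $\Omega_T$, set equal to $-\infty$ on $K=\bigcap_t\Omega_t$. We have $P(\Omega_t)=Ae^t$ for a constant $A$. For $\tau<T-3$, let $v$ be given by Theorem \ref{HI}(a) with $W=\Omega_\tau$. By the isoperimetric inequality, $|\{v<\tau+2\}|\to0$ as $\tau\to-\infty$. On the other hand, $|Dv|$ is bounded outside $\Omega_{T-2}$ independently of $\tau$. If $v\leq\tau+1$ at a point outside $\Omega_{T-1}$, then $v<\tau+2$ on a ball of fixed radius. Hence $\{v\leq\tau+1\}\subset\Omega_{T-1}$ for all sufficiently negative $\tau$.

We can therefore apply Theorem \ref{HI}(b) in $U=\Omega_T\setminus\overline\Omega_\tau$, with threshold $\tau+1$, to the pairs $(v+\delta,u_0)$ and $(u_0+\delta,v)$ for $\delta>0$. We obtain $\min\{v,\tau+1\}=\min\{u_0,\tau+1\}$ in $U$. The vector fields of $v$ and $u_0$ agree a.e.\ in $\Omega_{\tau+1}\setminus\overline\Omega_\tau$, because $Du_0\neq0$. Thus the function equal to $u_0$ in $\Omega_\tau$ and to $v$ elsewhere has the required properties.
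\end{proof}

From now on we set $q=1+\frac1{2n}$, and we fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\chi'>0$ on $(0,1)$. To a weak ancient solution $u$, with vector field $z$, we associate
\[
w=e^{-u},\qquad X=wz .
\]

\begin{lem}\label{flux}
Let $u$ be a weak ancient solution. Then $|K|=0$, $w\in L^q_{\rm loc}$, $u\in W^{1,1}_{\rm loc}$ and $\dv z=|Du|$ on all of $\R^{n+1}$. The distribution $\mu=\dv X$ is a nonzero finite measure supported in $K$, the solution comes out of $\mu$, and $P(\Omega_t)=\|\mu\|e^t$. For all $t\in\R$, $\beta\in(0,1)$ and all cutoffs $\eta$,
\begin{align}
e^{-t}\int\eta\,|D\one_{\Omega_t}|&=\int\eta\,d\mu+\int_{\Omega_t}\la X,D\eta\ra,\label{fluxid}\\
\int\eta\,|D\one_{\Omega_t}|&\leq\int_{\{u\geq t\}}|D\eta|,\label{outmin}\\
\int\eta\,|Dw^\beta|&\leq\frac{\beta}{1-\beta}\int w^\beta|D\eta|.\label{cacc}
\end{align}
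\end{lem}

\begin{proof}
If $g\in C^1(\R)$ vanishes near $-\infty$, then \eqref{calib} gives, on all of $\R^{n+1}$,
\begin{equation}\label{renorm}
\dv(g(u)z)=(g+g')(u)|Du|,\qquad \dv(g(u)X)=g'(u)\,w|Du|.
\end{equation}
When $g$ has compact support, we integrate the second identity and use the coarea formula to find $\int g'(t)e^{-t}P(\Omega_t)\,dt=0$. Thus $P(\Omega_t)=Ae^t$ for a.e.\ $t$, and $A>0$ because $\Omega_t$ is bounded and nonempty for large $t$. By the isoperimetric inequality,
\begin{equation}\label{volume}
|\Omega_t|\leq C(Ae^t)^{\frac{n+1}n}.
\end{equation}
This gives $|K|=0$ and $w\in L^q_{\rm loc}$. Since $\int_{\Omega_t}w^\beta|Du|=Ae^{(1-\beta)t}/(1-\beta)$ for $0\leq\beta<1$, we see by truncation that $u$ and $w^\beta$ belong to $W^{1,1}_{\rm loc}$. In the first identity of \eqref{renorm} we take $g(s)=\chi(s+k)e^{-\beta s}$ and let $k\to\infty$. The term containing $\chi'$ has integral $O(e^{-(1-\beta)k})$, so $\dv(w^\beta z)=(1-\beta)w^\beta|Du|$ on $\R^{n+1}$. This proves $\dv z=|Du|$ and \eqref{cacc}.

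Next we take $g(s)=\chi(1+(s-t)/\epsilon)$ and let $\epsilon\to0$. Since $\Omega_s\uparrow\Omega_t$ as $s\uparrow t$, the coarea formula and the lower semicontinuity of perimeter give
\[
\dv(\one_{\{u\geq t\}}z)\geq|D\one_{\Omega_t}|,\qquad \dv(\one_{\{u\geq t\}}X)\geq e^{-t}|D\one_{\Omega_t}|.
\]
The first inequality implies \eqref{outmin}. The left side of the second has mass $A$, while $P(\Omega_t)\geq\int_{\Omega_t}\dv z=Ae^t$. So the second inequality is an equality. As $t\to-\infty$ we have $\one_{\{u\geq t\}}X\to X$ in $L^1_{\rm loc}$, and the remaining statements follow, with $\|\mu\|=A$.
\end{proof}

\begin{lem}\label{potential}
Let $u$ be a weak ancient solution coming out of $\mu$. There is $C=C(n)$ such that, for every ball $B_r(x)$,
\begin{equation}\label{pot}
\frac{\mu(B_r(x))}{Cr^n}\leq\inf_{B_r(x)}w\leq\Big(\fint_{B_r(x)}w^q\Big)^{1/q}\leq C\sup_{\rho\geq r}\frac{\mu(B_\rho(x))}{\rho^n}.
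\end{equation}
\end{lem}

\begin{proof}
Balls are centred at $x$ unless otherwise indicated. We first prove the weak Harnack inequality
\begin{equation}\label{harnack}
\Big(\fint_{B_r}w^q\Big)^{1/q}\leq C\inf_{B_r}w.
\end{equation}
Since $B_r\subset B_{2r}(y)$ for $y\in B_r$, it is enough to bound the left side by $Cw(x)$, for $x\notin K$. Let $t<u(x)$ and $V(r)=|B_r\setminus\Omega_t|$, which is positive for all $r>0$. By \eqref{outmin}, $|D\one_{\Omega_t}|(B_r)\leq V'(r)$ for a.e.\ $r$. The isoperimetric inequality for $B_r\setminus\Omega_t$ gives $V^{n/(n+1)}\leq CV'$, so $V(r)\geq r^{n+1}/C$. Thus $h=(w^\beta-e^{-\beta t})_+$ vanishes on a fixed fraction of each $B_r$. The Poincar\'e inequality and \eqref{cacc} give
\[
\fint_{B_r}h\leq Cr\fint_{B_r}|Dw^\beta|\leq\frac{C\beta}{1-\beta}\Big(\fint_{B_{2r}}h+e^{-\beta t}\Big).
\]
We choose $\beta=\beta_0=q\,(\frac n{n+1})^k$, with $k=k(n)$ so large that the factor on the right is at most $\frac12$. Since $h\in L^1(\R^{n+1})$, iteration gives $\fint_{B_r}h\leq e^{-\beta_0t}$. Letting $t\uparrow u(x)$, we obtain $\fint_{B_r}w^{\beta_0}\leq2w(x)^{\beta_0}$ for all $r$. By \eqref{cacc} and the Sobolev inequality,
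\[
\Big(\fint_{B_r}w^{\beta\frac{n+1}n}\Big)^{\frac n{n+1}}\leq C(n,\beta)\fint_{B_{2r}}w^\beta\qquad\text{for }0<\beta<1 .
\]
As $q\frac n{n+1}<1$, we can apply this $k$ times, and \eqref{harnack} follows.

The first inequality in \eqref{pot} follows from \eqref{harnack}, because $\mu=\dv X$ implies $\mu(B_r)\leq r^{-1}\int_{B_{2r}}w$. For the last one, by \eqref{harnack} it suffices to show that $B_r\subset\Omega_t$ implies $e^{-t}\leq C\mu(B_{2\rho})/\rho^n$ for some $\rho\geq r$.

Let $0<\epsilon<3^{-n-1}$. Since $\Omega_t$ is bounded, there is a largest $\rho>r$ with $|\Omega_t\cap B_\rho|=\epsilon|B_\rho|$. Then $|\Omega_t\cap B_{3\rho}|\leq\epsilon|B_{3\rho}|<|B_\rho|$. Hence every $y\in\Omega_t\cap B_{2\rho}$ has distance $d(y)<\rho$ from $\partial\Omega_t$. By Vitali's lemma there are disjoint balls $B_{d(y_i)}(y_i)\subset\Omega_t\cap B_{3\rho}$ such that the balls $B_{5d(y_i)}(y_i)$ cover $\Omega_t\cap B_{2\rho}$. Each of the larger balls contains a point where $w=e^{-t}$. So \eqref{harnack} gives
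\[
\int_{\Omega_t\cap B_{2\rho}}w\leq Ce^{-t}|\Omega_t\cap B_{3\rho}|\leq C\epsilon\, e^{-t}\rho^{n+1}.
\]
The relative isoperimetric inequality and \eqref{fluxid} now yield
\[
C^{-1}\epsilon^{\frac n{n+1}}e^{-t}\rho^n\leq e^{-t}|D\one_{\Omega_t}|(B_\rho)\leq\mu(B_{2\rho})+C\epsilon\, e^{-t}\rho^n .
\]
For $\epsilon=\epsilon(n)$ small, the last term can be absorbed on the left.
\end{proof}

\section{Rigidity of solutions coming out of the same measure}

Given two weak ancient solutions $u_1,u_2$, with vector fields $z_1,z_2$, we measure the angle between their level sets by
\[
\E=\la Du_1-Du_2,z_1-z_2\ra=(|Du_1|+|Du_2|)(1-\la z_1,z_2\ra)\geq0 .
\]
Here we have used $Du_k=|Du_k|z_k$, which also gives
\begin{equation}\label{cross}
0\leq|Du_k|-\la z_i,Du_k\ra\leq\E\qquad\text{for }i,k\in\{1,2\}.
\end{equation}
For smooth solutions, $\E=0$ implies $z_1=z_2$, and taking the divergence we find $Du_1=Du_2$. We need a version of this fact which is stable under weak limits. It is not immediate, since $\E$ gives no information on $z_1-z_2$ where the gradients vanish, and since the limits are only $BV$ functions which need not be solutions.

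\begin{prop}\label{rigidity}
Let $u_1^j,u_2^j$ be two sequences of weak ancient solutions which are bounded in $L^1_{\rm loc}(\R^{n+1})$ and locally uniformly bounded from above. Suppose that $\E^j\to0$ in $L^1_{\rm loc}(\R^{n+1})$. Then a subsequence of $u_2^j-u_1^j$ converges in $L^1_{\rm loc}$ to a constant.
\end{prop}

\begin{proof}
Since $|Du_i^j|=\dv z_i^j$ and $|z_i^j|\leq1$, we have $\int_{B_r(x)}|Du_i^j|\leq Cr^n$ for all balls. Along a subsequence, $u_i^j\to u_i\in BV_{\rm loc}$ in $L^1_{\rm loc}$ and a.e., and $z_i^j\to z_i$ weakly$^*$ in $L^\infty$. We write $\mathbf u=(u_1,u_2)$. We have to prove that $Du_1=Du_2$.

Let $\zeta\in C^1(\R)$ be nonnegative and nondecreasing, with $\zeta'$ bounded near $-\infty$, and let $\Psi'=\zeta+\zeta'$. We pass to the limit in
\[
\dv(\zeta(u_k^j)z_i^j)=\zeta(u_k^j)|Du_i^j|+\zeta'(u_k^j)\la z_i^j,Du_k^j\ra .
\]
By \eqref{cross} and the lower semicontinuity of the total variation, for $i,k\in\{1,2\}$ we obtain
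\begin{align}
\dv(\zeta(u_k)z_i)&\geq|D\zeta(u_k)|,\label{lim1}\\
\dv(\zeta(u_k)z_k)&\geq|D\Psi(u_k)|.\label{lim2}
\end{align}

\emph{Step 1. The functions $u_k$ have no jumps.} Suppose that $x$ is an approximate jump point of $u_k$. After a rotation, $u_k(x+ry)$ converges in $L^1_{\rm loc}$, as $r\to0$, to a function equal to $t^\pm$ on $\{\pm y_{n+1}>0\}$, with $t^-<t^+$. Choose $\zeta=0$ on $(-\infty,t^-]$ and $\zeta=1$ on $[t^+,\infty)$. By \eqref{lim2}, $\int\eta|D\Psi(u_k)|\leq\int\zeta(u_k)|D\eta|$ for all cutoffs. This inequality is scale invariant, so in the limit
\[
(\Psi(t^+)-\Psi(t^-))\int_{\{y_{n+1}=0\}}\eta\,d\Hs^n\leq\int_{\{y_{n+1}>0\}}|D\eta|.
\]
Taking $\eta=\eta_0(y_1,\dots,y_n)(1-|y_{n+1}|/\epsilon)_+$ and letting $\epsilon\to0$, we find $\Psi(t^+)-\Psi(t^-)\leq1$. But this difference equals $1+\int_{t^-}^{t^+}\zeta>1$.

By the Federer--Vol'pert theorem \cite[Theorem 3.78]{AFP}, $\mathbf u$ has therefore a finite approximate limit at $\Hs^n$-a.e.\ point. From now on we use this representative. The chain rule \cite[Theorem 3.96]{AFP} reads $Dg(\mathbf u)=\sum_k\partial_kg(\mathbf u)Du_k$.

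\emph{Step 2. There is a countable set $S\subset\R^2$ such that $z_1=z_2$ a.e.\ on $\{\mathbf u\notin S\}$.} Let $\bar z=\frac12(z_1+z_2)$. Almost every point $x$ where $z_1\neq z_2$ is a Lebesgue point of $\bar z$ with $\theta=|\bar z(x)|<1$. Fix such a point, and let $A_t=\{u_k>t\}$. Approximating $\one_{(t,\infty)}$ by functions $\zeta$ in \eqref{lim1}, we see that $A_t$ has locally finite perimeter for every $t$, and that
\[
\int\eta\,|D\one_{A_t}|\leq-\int_{A_t}\la\bar z,D\eta\ra\leq\theta\int\eta\,|D\one_{A_t}|+\int|\bar z-\bar z(x)|\,|D\eta| .
\]
Hence $|D\one_{A_t}|(B_r(x))=o(r^n)$ as $r\to0$, uniformly in $t$. By the relative isoperimetric inequality, the function $t\mapsto|A_t\cap B_r(x)|/|B_r(x)|$ takes no value in $(\delta_r,1-\delta_r)$, where $\delta_r\to0$ as $r\to0$. Since it decreases from $1$ to $0$, it has a jump of size at least $1-2\delta_r$. This means that one level set of $u_k$ fills at least this fraction of $B_r(x)$. So $x$ is a density point of $\{u_k\in S_k\}$, where $S_k$ is the countable set of the values $t$ with $|\{u_k=t\}|>0$. The claim follows with $S=S_1\times S_2$.

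\emph{Step 3. Let $z=z_1$ and $\omega=\dv z$, the weak limit of the measures $|Du_1^j|\,dx$. Then, for all $g\in C^1_c(\R^2)$,}
\begin{equation}\label{transport}
|\dv(g(\mathbf u)z)|\leq\big(\sup|g+\partial_1g+\partial_2g|\big)\,\omega .
\end{equation}
Let $\kappa_i^j$ be the image of $|Du_i^j|\,dx$ under the map $x\mapsto(x,u_1^j(x),u_2^j(x))$. Along a subsequence, $\kappa_i^j$ converges weakly$^*$ to a Radon measure $\kappa_i$ on $\R^{n+1}\times\R^2$, with $\kappa_i(B_R\times\R^2)\leq CR^n$. By the coarea formula and \eqref{outmin}, for every open interval $I$ we have
\begin{equation}\label{noatoms}
\kappa_i\big(B_R\times\{(t_1,t_2):t_i\in I\}\big)\leq CR^n|I|.
\end{equation}
We compute $\dv(g(u_1^j,u_2^j)z_i^j)$, use \eqref{cross} and pass to the limit. For $\eta\in C^1_c(\R^{n+1})$, this gives
\begin{equation}\label{kinetic}
-\int g(\mathbf u)\la z_i,D\eta\ra=\int\eta g\,d\kappa_i+\int\eta\,\partial_1g\,d\kappa_1+\int\eta\,\partial_2g\,d\kappa_2 .
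\end{equation}
Subtracting the identities for $i=1$ and $i=2$, we obtain
\[
-\int g(\mathbf u)\la z_1-z_2,D\eta\ra=\int\eta g\,d(\kappa_1-\kappa_2).
\]
For fixed $\eta$, each side is the integral of $g$ against a finite signed measure on $\R^2$. The measure on the left is concentrated on the countable set $S$, by Step 2. The one on the right has no atoms, by \eqref{noatoms}. Since they are equal, both vanish. (A similar use of mutual singularity occurs with the weak Sard property in \cite{ABC}.) Thus $\kappa_1=\kappa_2$. As the projection of $\kappa_1$ on $\R^{n+1}$ is at most $\omega$, \eqref{transport} follows from \eqref{kinetic}.

\emph{Step 4. The derivative of $u_k$ along $z$.} We use the pairing of Anzellotti \cite{An} and Chen--Frid \cite{CF}, see also \cite{CDC}, and we prove the properties we need. Since $\omega(B_r(x))\leq Cr^n$ for all balls, $\omega$ vanishes on $\Hs^n$-null sets. For a locally bounded $v\in BV_{\rm loc}$ without jumps, we may thus define
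\[
(z,Dv)=\dv(vz)-v\,\omega .
\]
This expression is linear in $v$. The mollifications $v_\epsilon$ converge to $v$ $\Hs^n$-a.e., so $(z,Dv)$ is the distributional limit of $\la z,Dv_\epsilon\ra$. Hence it is a measure, and $|(z,Dv)|\leq|Dv|$.

Let $v_k=e^{u_k}$, $\mathbf v=(v_1,v_2)$ and $G\in C^1(\R^2)$. For $a\in\mathbb Q^2$, we apply the last inequality to $G(\mathbf v)-\la a,\mathbf v\ra$ and to $v_k$, and we find
\[
\Big|(z,DG(\mathbf v))-\sum_k\partial_kG(\mathbf v)(z,Dv_k)\Big|\leq2\sum_k|\partial_kG(\mathbf v)-a_k|\,|Dv_k| .
\]
Taking densities with respect to $|Dv_1|+|Dv_2|$, and then the infimum over $a$, we see that the left side vanishes. We set $p_k=e^{-u_k}(z,Dv_k)$, so that $|p_k|\leq|Du_k|$. We have shown that
\begin{equation}\label{chain}
\dv(g(\mathbf u)z)-g(\mathbf u)\,\omega=(z,Dg(\mathbf u))=\partial_1g(\mathbf u)\,p_1+\partial_2g(\mathbf u)\,p_2
\end{equation}
whenever $g(t_1,t_2)=G(e^{t_1},e^{t_2})$ with $G\in C^1(\R^2)$. This includes all $g\in C^1_c(\R^2)$, and $g=e^{mt_k}$ with $m\in\mathbb N$.

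\emph{Step 5. Conclusion.} We make three choices of $g$ in \eqref{chain}. With $g=e^{mt_k}$, inequality \eqref{lim1} becomes $\omega+mp_k\geq m|Du_k|$. Letting $m\to\infty$, we obtain $p_k=|Du_k|$.

Next let $g=m^{-1}\phi(t_1,t_2)\sin(m(t_2-t_1))$, with $\phi\in C_c^1(\R^2)$. Both $g$ and $\partial_1g+\partial_2g$ are $O(1/m)$. So \eqref{transport} and \eqref{chain} give
\[
|\phi(\mathbf u)|\,|\cos(m(u_2-u_1))|\,|p_2-p_1|\leq\frac{C(\phi)}m\big(\omega+|Du_1|+|Du_2|\big).
\]
The same holds with sine and cosine exchanged. We add the two inequalities and let $m\to\infty$. As $\phi$ is arbitrary, $p_1=p_2$, that is, $|Du_1|=|Du_2|$.

Finally, let $g\in C^1_c(\R^2)$ equal $t_1+t_2$ on an arbitrarily large disc. From $|(z,Dg(\mathbf u))|\leq|Dg(\mathbf u)|$ we obtain $|Du_1|+|Du_2|=p_1+p_2\leq|Du_1+Du_2|$. Together with $|Du_1|=|Du_2|$ and the strict convexity of the Euclidean ball, this implies $Du_1=Du_2$.
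\end{proof}

\begin{prop}\label{unique}
Two weak ancient solutions which come out of the same measure coincide.
\end{prop}

\begin{proof}
Let $u_1,u_2$ come out of $\mu$. Taking the supremum over $r$ on the left of \eqref{pot}, and letting $r\to0$ on the right, we see that both satisfy \eqref{twosided}. In particular, they have the same initial set $K=\{\Mx\mu=\infty\}$, and $f=u_2-u_1$ is bounded on $\R^{n+1}\setminus K$. We consider the vector field
\[
Y=fX_1-(e^f-1)X_2=w_1\big(fz_1-(1-e^{-f})z_2\big),
\]
which satisfies $|Y|\leq Cw_1$. Outside $K$ the fields $X_i$ are divergence free, and so $\dv Y=w_1\la Df,z_1-z_2\ra=-w_1\E$ there. On all of $\R^{n+1}$ we then have
\[
\dv(\chi(u_1+k)Y)=-\chi(u_1+k)\,w_1\E+\chi'(u_1+k)\la Y,Du_1\ra .
\]
The last term is bounded in absolute value by $C\chi'(u_1+k)w_1|Du_1|$, which converges weakly to $C\mu$ as $k\to\infty$ by \eqref{renorm}. By monotone convergence, $w_1\E$ is locally integrable on $\R^{n+1}$, and
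\begin{equation}\label{divY}
\dv Y=\sigma\mu-w_1\E\qquad\text{for some }\sigma\in L^\infty(\mu).
\end{equation}

We claim that $\sigma\leq0$ $\mu$-a.e. Since $|K|=0$, the measure $w_1\E\,dx$ is singular with respect to $\mu$. By the Besicovitch differentiation theorem, $\mu$-a.e.\ $x\in K$ satisfies
\begin{equation}\label{generic}
\int_{B_r(x)}w_1\E+\int_{B_r(x)}|\sigma-\sigma(x)|\,d\mu=o\big(\mu(B_r(x))\big)\quad\text{as }r\to0 .
\end{equation}
Fix such a point. Choose $r_j\geq1/j$ such that
\[
\lambda_j:=\frac{\mu(B_{r_j}(x))}{r_j^n}\geq\frac12\sup_{\rho\geq1/j}\frac{\mu(B_\rho(x))}{\rho^n}.
\]
Since $\Mx\mu(x)=\infty$, we have $\lambda_j\to\infty$, and thus $r_j\to0$. The rescaled solutions $u_i^j(y)=u_i(x+r_jy)+\log\lambda_j$ come out of the measures $\mu^j(A)=\mu(x+r_jA)/\mu(B_{r_j}(x))$, and
\[
\mu^j(B_1(0))=1,\qquad\mu^j(B_R(0))\leq2R^n\quad\text{for }R\geq1 .
\]
By Lemma \ref{potential}, the functions $w_i^j$ are bounded in $L^q_{\rm loc}$, and $w_i^j\geq R^{-n}/C$ on $B_R(0)$ for $R\geq1$. Moreover, by \eqref{generic},
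\[
\int_{B_R(0)}w_1^j\E^j=\frac1{\mu(B_{r_j}(x))}\int_{B_{Rr_j}(x)}w_1\E\ \longrightarrow\ 0 .
\]
So Proposition \ref{rigidity} applies: along a subsequence, the uniformly bounded functions $f^j=u_2^j-u_1^j$ converge in $L^1_{\rm loc}$ to a constant $c$. By H\"older's inequality,
\[
Y^j-\big(cX_1^j-(e^c-1)X_2^j\big)\to0\quad\text{in }L^1_{\rm loc}.
\]
The divergence of this field is $\big(\sigma(x+r_j\,\cdot)-(1+c-e^c)\big)\mu^j-w_1^j\E^j$. We test it with a smooth cutoff $\eta$ equal to $1$ on $B_1(0)$. Using \eqref{generic} and $\int\eta\,d\mu^j\geq1$, we obtain
\[
\sigma(x)=1+c-e^c\leq0,
\]
as claimed.

We now test \eqref{divY} with $\eta_T=1-\chi(u_1-T)$, which is a cutoff equal to $1$ near $K$. This gives
\begin{equation}\label{global}
\int\eta_T\,w_1\E+\int\chi'(u_1-T)\la Y,Du_1\ra=\int\sigma\,d\mu\leq0 .
\end{equation}
The second integral is bounded in absolute value by $C\int\chi'(u_1-T)w_1|Du_1|=C\|\mu\|$. Letting $T\to\infty$, we see that $w_1\E$ is integrable on $\R^{n+1}$. Let $Q(s)=s-1+e^{-s}$, which is positive for $s\neq0$. Then
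\[
\la Y,Du_1\ra=w_1|Du_1|\Big(Q(f)+(1-e^{-f})(1-\la z_1,z_2\ra)\Big)\geq w_1|Du_1|Q(f)-Cw_1\E,
\]
and \eqref{global} implies
\[
\int\eta_T\,w_1\E+\int\chi'(u_1-T)\,w_1|Du_1|Q(f)\leq C\int_{\{u_1\geq T\}}w_1\E .
\]
Letting $T\to\infty$, we find $\E=0$ a.e. The same inequality, for arbitrary $T$, then gives $fDu_1=0$ a.e. Exchanging the two solutions, we also have $fDu_2=0$ a.e. Hence $f^2\in W^{1,1}_{\rm loc}(\R^{n+1})$ has zero gradient and is constant. Since $Du_1$ does not vanish a.e., this constant is zero.
\end{proof}

We can now complete the proof of the classification.

\begin{proof}[Proof of Theorem \ref{main}]
(i) By Lemma \ref{flux}, $u$ comes out of a measure $\mu\neq0$ supported in $K$, and we have seen that Lemma \ref{potential} implies \eqref{twosided}. Thus $K=\{\Mx\mu=\infty\}\subset\supp\mu\subset K$, and $\mu$ is admissible.

(ii) Uniqueness is Proposition \ref{unique}. For existence, let $\mu$ be admissible, with support $K$. Take finite sums $\mu^j=\sum_lm_l\delta_{x_l}$, with $m_l>0$ and $x_l\in K$, which converge weakly to $\mu$ and have mass $\|\mu\|$. For fixed $j$, the spheres with centres $x_l$ and areas $m_le^t$ bound disjoint balls for very negative $t$. By Lemma \ref{extension} they extend to a weak ancient solution $u^j$, which comes out of $\mu^j$. In the proof of that lemma we take $\tau$ so negative that the radii at time $\tau$ are less than $1/j$. Then Theorem \ref{HI}(a) bounds $|Du^j|$ on each compact subset of $\R^{n+1}\setminus K$, uniformly for large $j$, and \eqref{twosided} bounds $|u^j|$ there.

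Along a subsequence, $u^j\to u$ locally uniformly outside $K$ and $z^j\to z$ weakly$^*$ in $L^\infty(\R^{n+1})$. Outside $K$, the functions $|Du^j|=\dv z^j$ converge weakly$^*$ in $L^\infty_{\rm loc}$ to $\dv z$, so $\dv z\geq|Du|$. They are also equal to $\dv(u^jz^j)-u^j\dv z^j$, which converges to $\la z,Du\ra\leq|Du|$. Hence \eqref{calib} holds outside $K$. Since $\liminf_j\mu^j(B)\geq\mu(B)$ for open balls, \eqref{twosided} gives
\[
C^{-1}\Mx\mu\leq e^{-u}\leq C\|\mu\|\dist(\cdot,K)^{-n}\quad\text{outside }K.
\]
The function $\Mx\mu$ is lower semicontinuous and infinite on $K$. Setting $u=-\infty$ on $K$, we therefore obtain a weak ancient solution. By Lemmas \ref{flux} and \ref{potential}, $|K|=0$ and $w^j$ is bounded in $L^q_{\rm loc}$. So $w^j\to w$ in $L^1_{\rm loc}(\R^{n+1})$, and $\dv X=\lim_j\dv X^j=\mu$.

(iii) Let $\mu_1\leq\mu_2$. Approximating $\mu_1$ and $\mu_2-\mu_1$ separately, we can take $\mu_1^j\leq\mu_2^j$ in the construction above. The explicit form of the solutions near the atoms shows that $u_2^j\leq u_1^j$ near each atom of $\mu_2^j$. By Theorem \ref{HI}(b) this holds everywhere, and in the limit $u_{\mu_2}\leq u_{\mu_1}$.

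Conversely, let $u_i=u_{\mu_i}$ and suppose that $\Omega^1_t\subset\Omega^2_t$ for very negative $t$. For a smooth cutoff $\eta$,
\[
\int\eta\,|D\one_{\Omega_t^2}|\geq\int_{\Omega_t^2}\dv(\eta z_1)\geq\int_{-\infty}^t\Big(\int\eta\,|D\one_{\Omega^1_s}|\Big)ds-|\Omega_t^2|\sup|D\eta| .
\]
We multiply by $e^{-t}$, let $t\to-\infty$ and use \eqref{volume}. This gives $\int\eta\,d\mu_2\geq\int\eta\,d\mu_1$.

(iv) This follows from Lemma \ref{extension}, from (i) and (ii), and from the uniqueness of smooth solutions forwards in time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sets}]
The set where a finite measure has infinite upper $n$-density is $\Hs^n$-null \cite[Theorem 2.56]{AFP}. Conversely, let $\Hs^n(K)=0$. For each $j\geq1$, cover $K$ by finitely many balls $B_{r_{jl}}(x_{jl})$ with $x_{jl}\in K$ and $\sum_lr_{jl}^n\leq4^{-j}$. The measure $\mu=\sum_{j,l}2^jr_{jl}^n\delta_{x_{jl}}$ is finite, and $\Mx\mu\geq2^j$ on $K$ for all $j$. So it is admissible, with support $K$. The statement on isometries follows from uniqueness.
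\end{proof}

\section{Smoothness of starshaped solutions and of tubes}

The solution $u_\mu$ need not be smooth for very negative times. For instance, the initial set of a smooth solution has finitely many components, so it cannot be a Cantor set. In this section we assume $n\geq2$ and prove smoothness in two cases. In the first one we obtain a complete classification of smooth solutions. A hypersurface is called strictly starshaped if $\la x,\nu\ra>0$ at all its points.

\begin{thm}\label{star}
Let $\mu$ be an admissible measure such that
\begin{equation}\label{starmeas}
\mu(\lambda A)\geq\lambda^n\mu(A)\quad\text{for all Borel sets $A$ and all }\lambda\in(0,1).
\end{equation}
Then the level sets of $u_\mu$ form a smooth, strictly starshaped solution of \eqref{IMCF}, defined for all $t\in\R$. Conversely, every smooth ancient solution whose domains $\Omega_t$ are starshaped is of this form, up to a translation. The supports of the admissible measures satisfying \eqref{starmeas} are exactly the nonempty compact sets $K$ which are starshaped about the origin and have $\Hs^n(K)=0$.
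\end{thm}

The proof combines Theorem \ref{main}(iii) with the following result, see \cite[Theorem 2.5]{HI08}.

\begin{thm}[Huisken--Ilmanen]\label{HIreg}
Let $N_0$ be a closed, strictly starshaped $C^1$ hypersurface with bounded nonnegative weak mean curvature. There is a smooth, strictly starshaped solution $N_t$ of \eqref{IMCF}, defined for all $t>0$ and expanding to infinity, which converges uniformly to $N_0$ as $t\to0$.
\end{thm}

\begin{lem}\label{starlem}
Let $v:\R^{n+1}\to[-\infty,\infty)$ be continuous and tend to $+\infty$ at infinity. Suppose that $v\leq\tau$ on a compact set $Z$, and that outside $Z$ the function $v$ is a weak solution with $v\geq\tau$.
\begin{enumerate}
\item[(a)] If $Z$ is starshaped about $y$, then $v(y+\lambda(x-y))\leq\max\{v(x),\tau\}$ for all $x$ and all $\lambda\in[0,1]$.
\item[(b)] If $Z$ is starshaped about every point of a ball $B_\epsilon(0)$, then the level sets $\{v=t\}$, $t>\tau$, form a smooth, strictly starshaped solution.
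\end{enumerate}
\end{lem}

\begin{proof}
For (a), assume $y=0$ and $0<\lambda<1$. Outside $Z$, the function $v(\cdot/\lambda)$ is a weak solution and is at least $\tau$. We apply Theorem \ref{HI}(b) to the pair $(v(\cdot/\lambda)+\delta,v)$, and then let $T\to\infty$ and $\delta\to0$. We obtain $v\leq v(\cdot/\lambda)$ outside $Z$, which gives the claim.

For (b), let $t>\tau$. By (a), the set $\{v<t\}$ is starshaped about every point of $B_\epsilon(0)$, so its boundary $N$ is a Lipschitz radial graph. Near $N$ this set minimizes $P(E)-\int_E|Dv|$, see \cite[\S1]{HI01}, and $|Dv|$ is bounded. The tangent cones of $N$ are thus minimal Lipschitz graphs, hence hyperplanes. By the regularity theory for almost minimizers of perimeter \cite[Part III]{Ma}, $N$ is of class $C^1$. Its weak mean curvature is bounded and nonnegative, and $\la x,\nu\ra\geq\epsilon$. Theorem \ref{HIreg} gives a smooth solution starting from $N$ at time $t$. Its arrival time coincides with $v$ outside $N$, by Theorem \ref{HI}(b). Since $t>\tau$ is arbitrary, (b) follows.
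\end{proof}

\begin{proof}[Proof of Theorem \ref{star}]
Let $u=u_\mu$. By Theorem \ref{main}(iii) and Remark 3, condition \eqref{starmeas} is equivalent to
\begin{equation}\label{staru}
u(\lambda x)\leq u(x)\quad\text{for all $x$ and all }\lambda\in(0,1).
\end{equation}
Assume that this holds, so that every $\Omega_t$ is starshaped about the origin. In order to use Lemma \ref{starlem}(b), we have to improve this to starshapedness about a ball.

Fix $\tau\in\R$ and $j\geq2$. The radial function of $\overline\Omega_\tau$ is upper semicontinuous, while that of $\Omega_{\tau+1/j}$ is lower semicontinuous and strictly larger. We choose a smooth function strictly between the two. It is the radial function of a smooth domain $W_j$, which is starshaped about a small ball centred at the origin. Let $v_j$ be the solution given by Theorem \ref{HI}(a) for $W_j$ and $\tau$. By comparison,
\begin{equation}\label{sandwich}
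u-\tfrac1j\leq v_j\leq\max\{u,\tau\}.
\end{equation}
By Lemma \ref{starlem}(b), the hypersurfaces $N_s=\{v_j=\tau+1+s\}$, $0\leq s\leq1$, form a smooth, strictly starshaped solution. By \eqref{sandwich} and the gradient bound in Theorem \ref{HI}(a), they satisfy $r_0\leq r:=|x|\leq R$ and $H\leq H_0$, with positive constants independent of $j$.

Let $L=\partial_s-H^{-2}\Delta$ and $\psi=\la x,\nu\ra>0$. The evolution equations, see \cite{HI08} or \cite[\S2]{CD}, give
\[
L\psi=\frac{|A|^2}{H^2}\psi\geq0,\qquad Lr=\frac{2\psi}{rH}-\frac{n-|\nabla r|^2}{rH^2}\leq\frac2H,
\]
where $A$ is the second fundamental form and $|\nabla r|^2=1-\psi^2/r^2$. We compare $\psi$ with an exponential barrier, in the manner of Korevaar \cite{Ko}:
\[
\Phi=\frac{r_0}2\exp\Big(-\frac{\Lambda(2R-r)}s\Big).
\]
For small $s$ we have $\psi>\Phi$. At a first point where $\psi=\Phi$ we would have $L\Phi\geq L\psi\geq0$. We would also have $\psi\leq r/2$, hence $|\nabla r|^2\geq\frac34$, and so
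\[
\frac{H^2L\Phi}{\Phi}\leq\frac{2RH_0^2\Lambda}{s^2}+\frac{2H_0\Lambda}s-\frac{3\Lambda^2}{4s^2}.
\]
The right side is negative for all $s\in(0,1]$ if $\Lambda=\Lambda(R,H_0)$ is large. So there is no such point, and $\psi>\epsilon:=\frac12r_0e^{-2\Lambda R}$ on $N_1$, with $\epsilon$ independent of $j$. It follows that $\{v_j\leq\tau+2\}$ is starshaped about every $y\in B_\epsilon(0)$. We apply Lemma \ref{starlem}(a) and let $j\to\infty$, using \eqref{sandwich}, to obtain
\[
u(y+\lambda(x-y))\leq\max\{u(x),\tau+2\}.
\]
Thus $\{u\leq\tau+2\}$ is starshaped about every point of $B_\epsilon(0)$. By Lemma \ref{starlem}(b), the solution is smooth and strictly starshaped for $t>\tau+2$. As $\tau$ is arbitrary, the first statement is proved.

Conversely, consider a smooth ancient solution with starshaped domains. By Theorem \ref{main}(iv) it agrees with some $u=u_\mu$ for very negative times. Let $t_k\to-\infty$, and let $\Omega_{t_k}$ be starshaped about $y_k$. After passing to a subsequence and translating, $y_k\to0$. Lemma \ref{starlem}(a) with $Z=\overline\Omega_{t_k}$ gives \eqref{staru} in the limit. So $\mu$ satisfies \eqref{starmeas}, and the two smooth solutions agree at all later times.

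It remains to describe the supports. The conditions on $K$ are necessary by \eqref{staru} and Corollary \ref{sets}. Let $K\subset B_R(0)$ satisfy them, let $\epsilon\in(0,1)$, and consider the compact set $\Theta=\{x/|x|:x\in K,\ |x|\geq\epsilon\}$. Since $s\Theta\subset K$ for $0<s\leq\epsilon$, Eilenberg's coarea inequality gives $\Hs^{n-1}(\Theta)=0$. We write $\Theta$ as a finite union of nonempty compact sets $\Theta_i$ of diameter at most $\rho_i\in(0,\epsilon]$, with $\sum_i\rho_i^{n-1}\leq\epsilon$. Let $x_i$ have the largest norm among the points of $K$ with direction in $\Theta_i$. The measure
\[
\mu_\epsilon=\epsilon^n\delta_0+\sum_i\rho_i^{n-1}\,\Hs^1\llcorner[0,x_i]
\]
is concentrated on $K$, satisfies \eqref{starmeas} and has mass at most $(R+1)\epsilon$. Every point of $K$ lies either in $B_\epsilon(0)$ or within distance $R\rho_i$ of a segment $[0,x_i]$, whose length is at least $\rho_i$. Hence $\Mx\mu_\epsilon\geq(R+1)^{-n}$ on $K$. The measure $\sum_{j\geq1}2^j\mu_{4^{-j}}$ is then admissible, satisfies \eqref{starmeas} and has support $K$.
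\end{proof}

We conclude with smooth solutions which are not starshaped.

\begin{thm}\label{tubes}
Let $\Sigma\subset\R^{n+1}$ be a smooth closed embedded submanifold of dimension $k$, with $1\leq k\leq n-1$. Let $\vartheta$ be a smooth positive function on $\Sigma$ and let $\mu=\vartheta\,\Hs^k\llcorner\Sigma$. For sufficiently negative $t$, the level sets of $u_\mu$ form a smooth solution of \eqref{IMCF}, and they bound tubular neighbourhoods of $\Sigma$.
\end{thm}

\begin{proof}
By Theorem \ref{main}(iv), it suffices to construct such a smooth solution coming out of $\mu$. Let $m=n-k$ and $\epsilon=e^{t/m}$, and define $\psi_0$ on $\Sigma$ by $\Hs^m(\mathbb S^m)e^{m\psi_0}=\vartheta$. We look for hypersurfaces parametrized on the unit normal bundle of $\Sigma$ by
\[
(x,\xi)\mapsto x+\epsilon\,e^{\psi(x,\xi,t)}\xi .
\]
We cover $\Sigma$ with finitely many charts, each with an orthonormal normal frame. In these charts $\xi\in\mathbb S^m$, and we write $\mathcal D=(\epsilon\partial_x,\nabla_\xi)$. After a dilation by $1/\epsilon$, the first and second $\mathcal D$-derivatives of the parametrization are smooth functions of $(x,\xi,\epsilon,\psi,\mathcal D\psi,\mathcal D^2\psi)$, up to $\epsilon=0$. Up to tangential diffeomorphisms, \eqref{IMCF} is thus equivalent to
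\[
\partial_t\psi=\frac{e^{-\psi}}{\epsilon H\la\xi,\nu\ra}-\frac1m=:G(x,\xi,\epsilon,\psi,\mathcal D\psi,\mathcal D^2\psi).
\]
For $\epsilon=0$ this is the equation for graphs over $\R^k\times\mathbb S^m$. Round cylinders solve the flow, so $G(x,\xi,0,\psi,0,0)=0$. For some $\delta>0$, the function $G$ is smooth and uniformly elliptic where $\epsilon$, $|\psi-\psi_0|$, $|\mathcal D\psi|$ and $|\mathcal D^2\psi|$ are at most $\delta$. Since $\mathcal D\psi_0$ and $\mathcal D^2\psi_0$ are $O(\epsilon)$, we have $|G|\leq C\epsilon$ on the functions $\psi_0+c$ with $|c|\leq\delta$.

Let $\tau<T$ be very negative, and let $\psi$ be the solution equal to $\psi_0$ at time $\tau$. Consider an interval $[\tau,t_1]\subset[\tau,T]$ on which $|\psi-\psi_0|\leq\delta$ and $|\mathcal D^l\psi|\leq\delta$ for $l=1,2,3$. The maximum principle gives
\[
|\psi-\psi_0|\leq C\int_\tau^te^{s/m}\,ds\leq C\epsilon .
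\]
Around a point $(x_0,\xi_0,t_0)$, we work in a parabolic cylinder of unit size in the variables $(e^{-t_0/m}(x-x_0),\xi,t)$. There $\psi$ is uniformly Lipschitz in time and $C^3$ in space. By interpolation, its second space derivatives are uniformly H\"older continuous in space and time. We apply the Schauder estimates to the differentiated equation; they hold up to $t=\tau$ because $\psi_0$ is smooth. We obtain $|\mathcal D^l\psi|\leq C_l$ for all $l$, with constants independent of $\tau$, $t_1$ and $T$. Interpolating again,
\[
|\mathcal D^l(\psi-\psi_0)|\leq C\epsilon^{1/4}\qquad\text{for }0\leq l\leq3 .
\]
If $T$ is fixed negative enough, this strictly improves the bounds we assumed. Hence the solution exists on $[\tau,T]$ and satisfies these estimates. As $\tau\to-\infty$, a subsequence converges to a smooth solution on $(-\infty,T]$. It is embedded, being a radial graph inside a tubular neighbourhood of $\Sigma$. Its area element is $(1+o(1))\,e^te^{m\psi_0}\,d\xi\,d\Hs^k$ as $t\to-\infty$, so it comes out of $\mu$.
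\end{proof}

\end{document}
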